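\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\LL}{\mathbb L}
\newcommand{\fu}{\mathfrak u}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\lG}{\underline{\Gamma}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\Perf}{Perf}
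\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Fun}{Fun}

\begin{document}

\title[Compact generation for derived stacks]{Compact generation for derived stacks with unbounded structure sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that quasi-coherent complexes on a derived algebraic stack in characteristic zero are compactly generated by perfect complexes, provided that the classical truncation is affine over a stack of finite type with affine stabilizers. Nothing is assumed about the derived structure: the structure sheaf may have infinitely many nonzero homotopy sheaves, and they need not be coherent. This answers a question of Drinfeld and Gaitsgory for all such stacks, and shows that every quasi-compact derived stack with affine diagonal in characteristic zero is perfect. The main tool is a theorem by which infinitely many successive obstructions to equivariance can be removed by one finite-dimensional unipotent extension of the group.
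\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the category $\QCoh(Y)$ of quasi-coherent complexes on a derived algebraic stack $Y$ over a field of characteristic zero. Our goal is to show that it is generated by perfect complexes.

For schemes this goes back to Thomason, Neeman, Bondal and Van den Bergh \cite{TT,Ne,BvdB}, and for derived schemes to \cite{BFN,To2}. Ben-Zvi, Francis and Nadler \cite{BFN} based their theory of integral transforms on this property, and verified it for quotients of quasi-projective derived schemes by linear actions. Drinfeld and Gaitsgory \cite{DG} studied quasi-compact stacks with affine stabilizers in general. They proved that perfect complexes on them are compact, and that $\QCoh(Y)$ is dualizable if $Y$ is almost of finite type and $\OO_Y$ is bounded. They left open whether $\QCoh(Y)$ is compactly generated. Hall and Rydh \cite{HR} proved that it is for classical stacks with quasi-finite separated diagonal and for those that are \'etale locally quotients of a suitable kind. By the theorem of Alper, Hall and Rydh \cite{AHR}, this covers classical stacks of finite type with affine diagonal whose closed points have reductive stabilizers. These results rest on local quotient presentations, which are not available near a point with a general stabilizer.

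Our main result is Theorem~\ref{th_main}. It says that \emph{$\QCoh(Y)$ is compactly generated by perfect complexes whenever the classical truncation of $Y$ admits an affine morphism to a stack of finite type with affine stabilizers}. The same holds with supports. The hypothesis involves only the classical truncation. It is satisfied by all QCA stacks of \cite{DG} that are locally almost of finite type, and by all quasi-compact derived stacks with quasi-affine diagonal. In particular $\OO_Y$ may be unbounded, as it often is for derived moduli stacks that are not quasi-smooth.

The generators are made of Koszul complexes. Let $x$ be a closed point with stabilizer $H$. A minimal Koszul complex at $x$ is unique up to a non-unique isomorphism, and the obstructions to making it $H$-equivariant lie in cohomology groups of degree at least $2$. Any one of them is killed by replacing $H$ with a unipotent extension $\widetilde H$. This costs nothing, because the direct image along $B\widetilde H\to BH$ preserves perfect complexes.

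The real difficulty comes from the unbounded derived structure. There is an obstruction for each homotopy sheaf of $\OO_Y$, and their degrees tend to infinity. For a fixed group only finitely many of them can be nonzero. But each extension raises the cohomological dimension of the group and brings new obstructions into play, so killing them one at a time leads to a group of infinite dimension. Theorem~\ref{th_tower} shows that one finite-dimensional extension is nevertheless enough. The reason is Lemma~\ref{lemma_B}: the cochain algebra of a free Lie algebra has a subalgebra which is acyclic in degrees at least $3$ and is \emph{zero} in large degrees. We solve all the equations inside this subalgebra.

With this we construct the generators supported at a closed point (Theorem~\ref{th_point}). They are glued by means of a theorem of Efimov \cite{Ef} on extensions of compactly generated categories. That theorem requires $\QCoh(Y)$ to be dualizable, which we prove for unbounded $\OO_Y$ by descent along a smooth cover (Proposition~\ref{prop_dual}). As applications we obtain the description of functors by integral kernels for all quasi-compact derived stacks with affine diagonal (Theorem~\ref{th_kernels}), and Thomason's localization theorem (Theorem~\ref{th_loc}).

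The restriction on the characteristic cannot be dropped: in characteristic $p$ there are no nonzero compact objects on $B\mathbb G_a$, see \cite{HNR}.

\section{Preliminaries}
\label{section_pre}

Throughout, $k$ is a field of characteristic zero. A \emph{stack} is a quasi-compact quasi-separated derived algebraic $1$-stack over $k$. An \emph{algebraic group} is an affine group scheme of finite type. Categories of complexes are stable $\infty$-categories, and all functors and fibre products are derived. A functor is \emph{continuous} if it preserves colimits. Gradings are cohomological, and $\pi_n=H^{-n}$.

The Postnikov truncations of a stack $Y$ are denoted by $Y_{\le n}$, and $Y^{\cl}=Y_{\le 0}$. The standard t-structure on $\QCoh(Y)$ is left complete, and its heart is the category of quasi-coherent sheaves on $Y^{\cl}$.

\begin{definition}
\label{def_model}
A \emph{model} of a stack $Y$ is an affine morphism $\varphi\colon Y^{\cl}\to X$, where $X$ is a classical stack of finite type over $k$ with affine stabilizers.
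\end{definition}

We do not require that $\varphi$ extend to $Y$.

\begin{example}
\label{ex_models}
If $Y^{\cl}$ is of finite type and has affine stabilizers, then the identity is a model. Any stack with quasi-affine diagonal also has a model. Indeed, by \cite{Ry2} the stack $Y^{\cl}$ is a filtered limit of stacks of finite type with affine transition maps, and by \cite[Theorem C]{Ry1} these eventually have quasi-affine diagonal.
\end{example}

For a closed subset $Z\subset |Y|$ with quasi-compact complement, $\QCoh_Z(Y)$ denotes the category of complexes that vanish outside $Z$. Its inclusion into $\QCoh(Y)$ has the continuous right adjoint $\lG_Z=\lG_Z\OO_Y\otimes-$. When a model is fixed and $Z\subset |X|$ is closed, we use the same notation for the preimage of $Z$.

\begin{theorem}[{\cite[Theorems 1.4.2 and 4.3.1]{DG}}]
\label{th_DG}
Let $X$ be a classical stack of finite type over $k$ with affine stabilizers. There is a number $d$ such that $H^i(X,M)=0$ for all $i>d$ and all quasi-coherent sheaves $M$. The category $\QCoh(X)$ is dualizable.
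\end{theorem}

The same bound $d$ then holds on any stack $Y$ with model $X$. Together with left completeness, it has the usual consequences, see \cite[\S 1.4]{DG}. The functor $R\Gamma(Y,-)$ is continuous, and the compact objects of $\QCoh(Y)$ are exactly the perfect complexes. For a morphism of stacks that have models, the direct image is continuous, has finite cohomological amplitude, and satisfies base change and the projection formula. We also recall that for an algebraic group $H$ the category $\QCoh(BH)$ is generated by finite-dimensional representations \cite{BFN}.

\begin{theorem}[{Efimov, \cite[\S\S 2, 3]{Ef}}]
\label{th_Ef}
Let $\cB$ be a presentable stable category.
\begin{enumerate}
\item If the functor $\cB\otimes-$ preserves fully faithful continuous functors between presentable stable categories, then $\cB$ is dualizable.
\item Suppose that $\cB$ is dualizable and that $\cA\subset\cB$ is a localizing subcategory generated by compact objects of $\cB$. If $\cB/\cA$ is compactly generated, then so is $\cB$.
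\end{enumerate}
\end{theorem}

A morphism $g$ is \emph{quasi-smooth} if it is locally of finite presentation and its cotangent complex $L_g$ has Tor-amplitude in degrees $\ge -1$. Such a morphism has finite Tor-dimension. A quasi-smooth closed immersion is locally given by the Koszul complex of finitely many functions \cite{KR}. A bounded above complex on $Y$ is perfect if its restriction to $Y^{\cl}$ is perfect \cite[\S 2.7.3]{SAG}.

We will use the following piece of deformation theory, see \cite[\S 7.4.2]{HA} and \cite[Chapter 1]{GR}.

\begin{lemma}
\label{lemma_lift}
Let $R$ be a classical $k$-algebra, let $n\ge 1$, and let $g\colon W\to Y_{\le n-1}\times\Spec R$ be a quasi-smooth morphism from an affine derived scheme. There is a morphism
$$o\colon L_g\to g^*(\pi_n\OO_Y)[n+2],$$
and each null-homotopy of $o$ determines an affine derived scheme, quasi-smooth over $Y_{\le n}\times\Spec R$, whose base change is $W$. Both constructions are natural in $R$. A compatible sequence of such liftings for all $n$ comes from an affine derived scheme that is quasi-smooth over $Y\times\Spec R$.
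\end{lemma}

Here $o$ is the composition of $L_g\to g^*L_{Y_{\le n-1}}[1]$ with the derivation that defines the square-zero extension $Y_{\le n}$. For an individual $W$ the class $o$ vanishes for degree reasons. In particular, if $V_0\to X$ is a smooth morphism from an affine scheme, then $V_0\times_XY^{\cl}$ lifts to an affine derived scheme $V$ smooth over $Y$. We call $V$ a \emph{lifting of the chart} $V_0$.

\section{Cochains of free Lie algebras}
\label{section_free}

In this section we prove the algebraic statement on which the paper rests.

Let $H$ be an algebraic group. Choose a Levi decomposition $H=G\ltimes U$, where $G$ is linearly reductive and $U$ is unipotent, and let $\fu$ be the Lie algebra of $U$. Let $\ff$ be the free Lie algebra on the $G$-module $\fu$, and let $\ff_m$ be its quotient by the brackets of length greater than $m$. For large $m$ there is a $G$-equivariant surjection $\ff_m\to\fu$. Denote its kernel by $\fn_m$. If $U_m$ is the unipotent group with Lie algebra $\ff_m$, then
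$$H_m=G\ltimes U_m\longrightarrow H$$
is a \emph{unipotent extension}, that is, a surjection of algebraic groups with unipotent kernel.

Consider the Chevalley--Eilenberg algebras
$$E=C^*(\fu)\ \subset\ C=\bigcup_m C^*(\ff_m).$$
They are commutative dg algebras in the category of $G$-modules. We use the standard identification of the cohomology of a unipotent group with that of its Lie algebra.

\begin{lemma}
\label{lemma_free}
For any representation $M$ of $U$ and any $i\ge 2$ one has $\varinjlim_m H^i(U_m,M)=0$. Consequently $\varinjlim_m H^i(H_m,M)=0$ for any representation $M$ of $H$ and any $i\ge 2$.
\end{lemma}

\begin{proof}
The complex $C$ is the graded dual of the chain complex of $\ff$, with respect to the grading by length. A free Lie algebra has no homology in degrees $\ge 2$. This proves the claim for $M=k$. Any representation of $U$ is a union of finite iterated extensions of copies of $k$. The second claim follows by taking $G$-invariants.
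\end{proof}

\begin{lemma}
\label{lemma_B}
There is a $G$-invariant dg subalgebra $B$ with $E\subset B\subset C$ such that
\begin{enumerate}
\item $B^i=0$ for $i>2\dim\fu$;
\item $H^i(B)=0$ for $i\ge 3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Fil^p\subset C$ be the $p$-th power of the ideal generated by $\fu^*\subset C^1$. This is the Hochschild--Serre filtration. It is multiplicative, $\Fil^p=0$ for $p>\dim\fu$, and there is an isomorphism of complexes
$$\Fil^r/\Fil^{r+1}\cong\Lambda^r\fu^*\otimes\bigcup_m C^*(\fn_m)[-r].$$
By Shapiro's lemma $H^q(\fn_m,k)=H^q(U_m,\OO(U))$. So Lemma~\ref{lemma_free} gives
$$H^i(\Fil^r/\Fil^{r+1})=0\quad\text{for } i\ge r+2.$$
Hence $H^{i-1}(C/\Fil^p)=0$ for $i\ge p+2$. Since $H^i(C)=0$ for $i\ge 2$, we obtain
\begin{equation}
\label{eq_fil}
H^i(\Fil^p)=0\quad\text{for } i\ge p+2.
\end{equation}

We truncate along a line of slope $1/2$, in the manner of Deligne's d\'ecalage:
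$$B^i=\bigl\{c\in C^i\cap\Fil^{\lceil i/2\rceil}\ \big|\ dc\in\Fil^{\lceil (i+1)/2\rceil}\bigr\}.$$
This is a $G$-invariant subcomplex containing $E$, and it satisfies (1). It is a subalgebra by the Leibniz rule and the inequality $\lceil a/2\rceil+\lceil b/2\rceil\ge\lceil (a+b)/2\rceil$.

Let $c\in B^i$ be a cocycle with $i\ge 3$, and put $p=\lceil (i-1)/2\rceil$. Then $c\in\Fil^p$ and $i\ge p+2$. By \eqref{eq_fil}, $c=db$ for some $b\in C^{i-1}\cap\Fil^p$. As $db\in\Fil^{\lceil i/2\rceil}$, the element $b$ lies in $B^{i-1}$. This proves (2).
\end{proof}

\begin{proposition}
\label{prop_sullivan}
Let $E=A_0\subset A_1\subset\ldots$ be commutative dg algebras in $G$-modules such that
$$A_{i+1}=A_i\otimes\Sym(M_i^*[-a_i]),\qquad d(M_i^*)\subset A_i,$$
where the $M_i$ are finite-dimensional $G$-modules, $a_i\ge 2$, and $a_i\to\infty$. Then for some $m$ the inclusion $E\subset C^*(\ff_m)$ extends to a $G$-equivariant homomorphism $\bigcup_iA_i\to C^*(\ff_m)$.
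\end{proposition}

\begin{proof}
We construct compatible homomorphisms $\psi\colon A_i\to B$ by induction. Suppose that $\psi$ is defined on $A_i$. Then $\psi\circ d$ maps $M_i^*$ to cocycles of degree $a_i+1\ge 3$, and these are coboundaries in $B$. Since $G$ is linearly reductive, $\psi\circ d$ lifts to an equivariant map $M_i^*\to B^{a_i}$. This defines $\psi$ on $A_{i+1}$.

The homomorphism $\psi$ kills all generators of degree greater than $2\dim\fu$. There are only finitely many other generators, so their images lie in one subalgebra $C^*(\ff_m)$.
\end{proof}

\section{Towers of torsors and unipotent extensions}
\label{section_towers}

In this section Proposition~\ref{prop_sullivan} is translated into geometry. Parameter spaces will be \emph{prestacks}, by which we mean functors from classical $k$-algebras to spaces. A complex on a prestack $T$, or a family of affine derived schemes over $T$, is a compatible system of such objects over all points $\Spec R\to T$. For $T=BH$ these are the usual notions, by smooth descent.

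\begin{definition}
\label{def_torsor}
Let $\cE\in\QCoh(T)$ have finite Tor-amplitude contained in degrees $\le -j$, and let $o\colon\OO_T\to\cE[1]$ be a morphism. Let $T'\to T$ be the prestack whose fibre over a point $t\colon\Spec R\to T$ is the space of null-homotopies of $t^*o$. We call $T'\to T$ a \emph{torsor of level $j$}.
\end{definition}

Thus a morphism $S\to T$ lifts to $T'$ if and only if $o$ vanishes in $H^1(S,\cE)$.

Call $T$ \emph{homogeneous} if it has a $k$-point to which every point $\Spec R\to T$ is \'etale locally isomorphic. The stack $BH$ is homogeneous. A torsor of level $\ge 1$ has nonempty connected fibres over affine schemes, so it is homogeneous if its base is. On a homogeneous prestack every complex is locally a complex of $k$-vector spaces tensored with $R$. Therefore its cohomology sheaves are flat, and they and the truncations commute with base change.

\begin{theorem}
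\label{th_tower}
Let $H$ be an algebraic group and let
$$BH=T_0\leftarrow T_1\leftarrow T_2\leftarrow\ldots$$
be a tower in which $T_{n+1}\to T_n$ is a torsor of level $j_n\ge 1$. Suppose that $j_n\to\infty$. Then there is a unipotent extension $\widetilde H\to H$ such that the morphism $B\widetilde H\to BH$ lifts to $\varprojlim T_n$.
\end{theorem}

\begin{proof}
Denote by $(\cE_n,o_n)$ the data defining $T_{n+1}$.

\emph{Step 1.} The complex $\cE_0$ is bounded and lies in degrees $\le -1$. By Lemma~\ref{lemma_free}, $\varinjlim_mH^1(BH_m,\cE_0)=0$, so $BH_m$ lifts to $T_1$ for some $m$. We replace $H$ by $H_m$ and pull back the rest of the tower. A composition of unipotent extensions is a unipotent extension. After repeating this finitely many times, we may assume that $j_n\ge 2$ for all $n$. From now on $H=G\ltimes U$ is fixed.

\emph{Step 2.} We construct a tower of higher stacks
$$BH=S_0\leftarrow S_1\leftarrow\ldots$$
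and compatible morphisms $S_{i(n)}\to T_n$ over $BH$. Each $S_{i+1}$ will be the torsor defined by a class in $H^{a_i+1}(S_i,M_i)$, where $M_i$ is a finite-dimensional $G$-module, $a_i\ge 2$, and $a_i\to\infty$. (We allow $M_i=0$.)

Any such $S_i$ is a smooth higher Artin stack with a smooth hypercover by affine schemes, and the fibres of $S_i\to BH$ are simply connected. Therefore quasi-coherent sheaves on $S_i$ are the same as representations of $H$, and their cohomology commutes with filtered colimits.

Suppose that $S=S_{i(n)}\to T_n$ is constructed. It is enough to kill the class $o_n\in H^1(S,\cE_n)$ by finitely many further torsors with $a_i\ge j_n$. Let $M$ be the top cohomology sheaf of $\cE_n$, sitting in degree $-a\le -j_n$. The image of $o_n$ in $H^{a+1}(S,M)$ comes from a finite-dimensional subrepresentation $M'\subset M$. The latter has a finite filtration on whose quotients $U$ acts trivially. Take the image of our class in the cohomology of the top quotient and pass to the torsor that it defines. There the class comes from the next term of the filtration. After finitely many such steps the image of $o_n$ in $H^{a+1}(-,M)$ is zero, so that $o_n$ comes from $\tau^{<-a}\cE_n$. We continue with this complex. As $\cE_n$ is bounded, the process ends.

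\emph{Step 3.} For a commutative dg algebra $A$, let $\Spec A$ be the prestack $R\mapsto\operatorname{Map}(A,R)$. We need three facts from To\"en's algebraic version \cite{To1} of Sullivan's theory:
\begin{itemize}
\item $\Spec C^*(\fu)=BU$, naturally in the unipotent group $U$;
\item $\Spec\Sym(M^*[-a])=K(M,a)$ for a finite-dimensional $M$;
\item if $H^{<0}(A)=0$ and $H^0(A)=k$, then $A\to R\Gamma(\Spec A,\OO)$ is a quasi-isomorphism.
\end{itemize}
If $A$ is an algebra in $G$-modules, let $\Spec_GA$ be its relative spectrum over $BG$. Then $S_0=\Spec_GE$.

Suppose that $S_i=\Spec_GA_i$. By the third fact,
$$H^{a_i+1}(S_i,M_i)=(H^{a_i+1}(A_i)\otimes M_i)^G.$$
So the class defining $S_{i+1}$ is represented by an equivariant map from $M_i^*$ to cocycles of $A_i$. Use this map as the differential on the new generators of $A_{i+1}=A_i\otimes\Sym(M_i^*[-a_i])$. The functor $\Spec_G$ takes homotopy pushouts to fibre products, hence $S_{i+1}=\Spec_GA_{i+1}$.

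Now Proposition~\ref{prop_sullivan} gives compatible morphisms over $BH$ from $BH_m=\Spec_GC^*(\ff_m)$ to all $S_i$, and hence to all $T_n$.
\end{proof}

\begin{remark}
The cohomological dimension of $B\widetilde H$ is in general much larger than $2\dim\fu$, and the obstruction groups in the intermediate degrees do not vanish. The point of Lemma~\ref{lemma_B} is that the first liftings can be chosen so that all later obstruction cocycles are identically zero.
\end{remark}

\section{Perfect complexes supported at a closed point}
\label{section_point}

In this section $Y$ is a stack with a model $\varphi\colon Y^{\cl}\to X$, and $x\in X(k)$ is a point with stabilizer $H$ such that $BH\to X$ is a closed immersion. We construct generators of $\QCoh_x(Y)$.

\begin{proposition}
\label{prop_W}
There exist a unipotent extension $\widetilde H\to H$ and stacks $W_X$ and $W$, affine over $B\widetilde H$, with quasi-smooth morphisms
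$$W_X\to X\times B\widetilde H,\qquad W\to Y\times B\widetilde H,$$
such that
\begin{enumerate}
\item $W_X^{\cl}=B\widetilde H$, mapping to $X$ through $BH$, and $\bigoplus_i\pi_i\OO_{W_X}$ is a finite-dimensional representation of $\widetilde H$;
\item $W\times_YY^{\cl}\cong W_X\times_XY^{\cl}$ over $Y^{\cl}\times B\widetilde H$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build a tower over $BH$ that carries universal families of the required kind.

\emph{Step 1.} The first part of the tower is a derived variant of Schlessinger's construction of a hull \cite{Sch}. We define homogeneous prestacks $T_n$, families $W_n\to T_n$ of affine derived schemes, and morphisms $W_n\to X$, with the following properties. The sheaf $\pi_0\OO_{W_n}$ is $\OO_{T_n}$. The sheaves $\pi_i\OO_{W_n}$ are vector bundles on $T_n$ and vanish for $i>n$. Finally, the complex
$$\LL_n=L_{W_n/X\times T_n}|_{T_n}$$
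has $\pi_i\LL_n=0$ for $2\le i\le n+1$. Note that $\LL_n$ is connective and almost perfect, so its homotopy sheaves are vector bundles by homogeneity.

We start with $W_0=T_0=BH$. Given $W_n$, put $M=\pi_{n+2}\LL_n$. There is a triangle
$$M[n+2]\to\tau^{\ge -n-2}\LL_n\to\tau^{\ge -1}\LL_n\to M[n+3].$$
Let $T_{n+1}$ be the prestack of null-homotopies of the last arrow. It is a torsor of level $n+1$, with $\cE=(\tau^{\ge -1}\LL_n)^\vee\otimes M[n+2]$. Over $T_{n+1}$ the triangle is split. So we get a morphism $\LL_n\to M[n+2]$ inducing the identity on $\pi_{n+2}$. It defines a square-zero extension $W_{n+1}$ of $W_n$ by $M[n+1]$ over $X\times T_{n+1}$.

Let us check the condition on $\LL_{n+1}$. Consider the triangle
$$\LL_{n+1}\to\LL_n\to L_{W_n/W_{n+1}}|_{T_{n+1}}.$$
By the connectivity estimate \cite[Theorem 7.4.3.12]{HA}, the sheaves $\pi_i$ of the third term agree for $i\le n+3$ with those of $\OO_{T_{n+1}}\otimes_{\OO_{W_{n+1}}}M[n+2]$. Since $\pi_0\OO_{W_{n+1}}=\OO_{T_{n+1}}$, they are $M$ for $i=n+2$ and zero for the other $i\le n+3$. The second arrow is an isomorphism on $\pi_{n+2}$. Therefore $\pi_{n+2}\LL_{n+1}=0$, and $\pi_i\LL_{n+1}=\pi_i\LL_n$ for $i\le n+1$.

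This process stabilizes. Indeed, choose compatible $k$-points of the $T_n$. The fibres of the $W_n$ are the Postnikov truncations of an affine derived scheme $\Spec A$ over $X$, with $\pi_0A=k$ and all $\pi_iA$ finite-dimensional. Its cotangent complex over $X$ is almost perfect, and its fibre at the only point lies in degrees $-1$ and $0$. Hence $\Spec A\to X$ is quasi-smooth. As $X$ is classical, $\pi_iA=0$ for all $i$ greater than some $N$. By homogeneity $W_N\to X\times T_N$ is quasi-smooth. We stop this part of the tower at $T_N$.

\emph{Step 2.} The family $W^{(0)}=W_N\times_XY^{\cl}$ is affine over $T_N$, because $\varphi$ is affine. It is quasi-smooth over $Y^{\cl}\times T_N$. Suppose that it has been lifted to a family
$$g\colon W^{(n-1)}\to Y_{\le n-1}\times T_{N+n-1},$$
and let $r$ be the projection to $T_{N+n-1}$. The morphism $o$ of Lemma~\ref{lemma_lift} is a section of $\cE[1]$, where
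$$\cE=r_*\bigl(L_g^\vee\otimes g^*\pi_n\OO_Y\bigr)[n+1].$$
Here $r$ is affine, $g$ has finite Tor-dimension, and $L_g^\vee$ has Tor-amplitude in $[0,1]$. So $\cE$ has finite Tor-amplitude contained in degrees $\le -n$. The null-homotopies of $o$ form a torsor $T_{N+n}\to T_{N+n-1}$ of level $n$, which carries the next lifting $W^{(n)}$.

\emph{Step 3.} The levels in the whole tower are $1,2,\ldots,N,1,2,3,\ldots$. By Theorem~\ref{th_tower}, some $B\widetilde H$ maps to its limit. Let $W_X$ be the pullback of $W_N$ to $B\widetilde H$. By the last assertion of Lemma~\ref{lemma_lift}, the pullbacks of the $W^{(n)}$ come from a stack $W$ over $Y\times B\widetilde H$. Properties (1) and (2) hold by construction.
\end{proof}

\begin{theorem}
\label{th_point}
The category $\QCoh_x(Y)$ is generated by perfect complexes.
\end{theorem}

\begin{proof}
Denote the projections by $g\colon W\to Y$ and $r\colon W\to B\widetilde H$, and similarly by $g_X$ and $r_X$ for $W_X$. For a finite-dimensional representation $M$ of $\widetilde H$ put
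$$Q_M=g_*r^*M\in\QCoh_x(Y).$$

Let us show that $Q_M$ is perfect. It is bounded above, and by base change its restriction to $Y^{\cl}$ is $\varphi^*g_{X*}r_X^*M$. So it suffices to show that $g_{X*}r_X^*M$ is perfect. This complex has finite Tor-amplitude by the projection formula, since $g_X$ has finite Tor-dimension. Further, $r_X^*M$ is a finite iterated extension of shifts of finite-dimensional representations of $\widetilde H$, viewed as sheaves on $W_X^{\cl}$. The direct image of such a representation on $BH$ is its cohomology with respect to the unipotent group $\ker(\widetilde H\to H)$, which is finite-dimensional. As $BH\to X$ is a closed immersion, $g_{X*}r_X^*M$ has bounded coherent cohomology. Hence it is perfect.

Now let $F\in\QCoh_x(Y)$ be right orthogonal to all the complexes $Q_M^\vee$. By the projection formula,
$$0=R\Gamma(Y,Q_M\otimes F)=R\Gamma(W,r^*M\otimes g^*F)=R\Gamma(B\widetilde H,M\otimes r_*g^*F)$$
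for all $M$. Therefore $r_*g^*F=0$. Since $r$ is affine, $g^*F=0$.

It remains to deduce that $F=0$. For this we may assume that $k$ is algebraically closed. As $H$ is smooth, slicing a smooth chart gives a smooth morphism $V_0\to X$ from an affine scheme such that $V_0\times_XBH$ is a single reduced point $v$. Let $V\to Y$ be a lifting of this chart. Its image contains $\varphi^{-1}(x)$, so it is enough to show that $F|_V=0$.

Consider the affine derived scheme $W'=W\times_{B\widetilde H}\Spec k$. It is quasi-smooth over $Y$, and its classical truncation is the classical fibre of $V^{\cl}\to V_0$ over $v$. Since $V\to Y$ is smooth, the embedding of this fibre extends to a morphism $W'\to V$ over $Y$. This morphism is a quasi-smooth closed immersion, and $F|_V$ is supported on its image.

Thus locally on $V$ there are functions $f_1,\ldots,f_s$ such that $F[f_i^{-1}]=0$ for all $i$, and the tensor product of $F$ with the Koszul complex $\mathrm{Kos}(f_1,\ldots,f_s)$ is zero. Then $f_s$ acts invertibly on $F\otimes\mathrm{Kos}(f_1,\ldots,f_{s-1})$, while inverting $f_s$ kills this complex. So this complex is zero as well. By descending induction $F|_V=0$.
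\end{proof}

\section{Gluing of compact generators}
\label{section_gluing}

In this section we pass from closed points to arbitrary closed subsets. A non-closed point is first turned into a closed one by an extension of the base field.

Fix a model $\varphi\colon Y^{\cl}\to X$. For a closed subset $Z\subset|X|$, let $\cC_Z\subset\QCoh_Z(Y)$ be the category of those $F$ for which $\lG_{Z'}F=0$ for all closed $Z'\subsetneq Z$. It is closed under colimits. It is equivalent to the quotient of $\QCoh_Z(Y)$ by the localizing subcategory generated by all such $\QCoh_{Z'}(Y)$.

\begin{lemma}
\label{lemma_generic}
The category $\cC_Z$ is compactly generated.
\end{lemma}

\begin{proof}
If $Z$ is empty or reducible, then $\cC_Z=0$ by the Mayer--Vietoris triangle. Let $Z$ be irreducible, with the reduced structure. The category $\cC_Z$ does not change when $X$ is replaced by an open substack that meets $Z$.

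By generic flatness of the inertia, we may assume that $Z$ is a gerbe over a smooth connected affine scheme $\overline Z$. Let $n=\dim\overline Z$. Shrinking further, we find a connected finite \'etale cover $S\to\overline Z$ over which the gerbe has a section. Put
$$D=Z\times_{\overline Z}S\ \subset\ X\times S.$$
This is a closed substack, finite and \'etale over $Z$. Let $K$ be the function field of $S$. The generic fibre of $D\to S$ is a closed substack $BH\subset X_K$, corresponding to a point $x\in X(K)$. By Theorem~\ref{th_point} over the field $K$, the category $\QCoh_x(Y_K)$ is compactly generated.

Let $\pr\colon Y\times S\to Y$ be the projection. We claim that the functor
$$\pr_*\colon\QCoh_D(Y\times S)\to\QCoh_Z(Y)$$
has the right adjoint
$$\Phi(F)=\lG_D(\pr^*F\otimes\omega_S[n]).$$
Indeed, take a smooth projective compactification $S\subset S'$. Since $D$ is finite over $X$, it is closed in $X\times S'$. So we may replace $S$ by $S'$. The claim is then Serre duality on $S'$, tensored with $\QCoh(Y)$.

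The functor $\Phi$ is continuous. Let us show that it is conservative. \'Etale locally on $Z$, the substack $D$ is a disjoint union of sections of the smooth morphism $Z\times S\to Z$. Hence for a quasi-coherent $\OO_Z$-module $M$, the local cohomology of $M\boxtimes\omega_S$ along $D$ is concentrated in degree $n$, and it is nonzero if $M\ne 0$. Every quasi-coherent sheaf on $X$ supported on $Z$ is a union of finite iterated extensions of $\OO_Z$-modules, so the same holds for it. Applying $\varphi_*$, we see that $\Phi$ takes nonzero objects of the heart to nonzero objects of the heart. Since $\Phi$ has finite cohomological amplitude, it is t-exact and conservative.

The category $\QCoh_x(Y_K)$ is the full subcategory of $\QCoh_D(Y\times S)$ on which all nonzero functions $t\in\OO(\overline Z)\subset\OO(S)$ act invertibly. The zero set of $t$ on $D$ is the preimage of its zero set on $Z$. So this subcategory consists of the objects annihilated by $\pr^*\lG_{Z'}\OO_Y\otimes-$ for all closed $Z'\subsetneq Z$. The functors $\pr_*$ and $\Phi$ are $\QCoh(Y)$-linear, hence they restrict to an adjoint pair between $\QCoh_x(Y_K)$ and $\cC_Z$. A functor with a continuous conservative right adjoint takes compact generators to compact generators.
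\end{proof}

\begin{proposition}
\label{prop_glue}
Suppose that $\QCoh(Y)$ is dualizable. Then for every closed $Z\subset|X|$ the category $\QCoh_Z(Y)$ is generated by perfect complexes.
\end{proposition}

\begin{proof}
The category $\cB=\QCoh_Z(Y)$ is a retract of $\QCoh(Y)$, so it is dualizable. Since $\lG_Z$ is continuous, the compact objects of $\cB$ are exactly the perfect complexes supported on $Z$.

We use Noetherian induction on $Z$. Let $\cA\subset\cB$ be the localizing subcategory generated by the $\QCoh_{Z'}(Y)$ with $Z'\subsetneq Z$. By the induction hypothesis it is generated by compact objects of $\cB$. The quotient $\cB/\cA\cong\cC_Z$ is compactly generated by Lemma~\ref{lemma_generic}. It remains to apply Theorem~\ref{th_Ef}(2).
\end{proof}

\section{Descent along a smooth cover and the main theorem}
\label{section_main}

In this section we remove the assumption of dualizability. Theorem~\ref{th_DG} provides it for the model $X$, and we transfer it to $Y$. For this we show that a smooth cover of $Y$ is descendable in the sense of Mathew \cite{Ma}. The use of ghost and phantom maps below is standard, compare \cite{Ch}.

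Let $p_0\colon V_0\to X$ be a smooth surjection from an affine scheme, and let $p\colon V\to Y$ be a lifting of this chart. Define $I_0$ and $I$ by the triangles
$$I_0\to\OO_X\to p_{0*}\OO_{V_0},\qquad I\to\OO_Y\to p_*\OO_V.$$
By base change $I|_{Y^{\cl}}=\varphi^*I_0$. The complex $p_{0*}\OO_{V_0}$ has finite Tor-amplitude in degrees $\ge 0$, and the morphism $I_0\to\OO_X$ becomes zero on $V_0$. Hence $I_0$ has Tor-amplitude in $[1,c]$ for some $c$.

\begin{lemma}
\label{lemma_descX}
The morphism $I_0^{\otimes e}\to\OO_X$ is zero for some $e$.
\end{lemma}

\begin{proof}
For any $F\in\QCoh(X)$ the morphism $I_0\otimes F\to F$ vanishes on $V_0$, so it is zero on cohomology sheaves. It therefore raises by one the filtration on $H^*(X,-)$ coming from the hypercohomology spectral sequence. This filtration has at most $d+1$ steps, where $d$ is as in Theorem~\ref{th_DG}.

Put $J=I_0^{\otimes(d+1)}$. Then $J\otimes F\to F$ is zero on $H^*(X,-)$ for all $F$. Replacing $F$ by $F\otimes P^\vee$, we see that this morphism is a \emph{phantom}: its composition with any morphism from a perfect complex $P$ is zero.

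By Theorem~\ref{th_DG} and Proposition~\ref{prop_glue}, the category $\QCoh(X)$ is compactly generated. The restriction of $J\otimes J$ to any smooth affine chart is bounded and has countably generated cohomology. Since $\QCoh(X)$ is a countable limit of the categories of complexes on such charts, $J\otimes J$ is $\aleph_1$-compact. So it is the colimit of a sequence of perfect complexes $P_i$, and there is a triangle
$$\bigoplus P_i\to\bigoplus P_i\to J\otimes J\to\bigoplus P_i[1].$$
The phantom $J\otimes J\to J$ factors through $\bigoplus P_i[1]$. Hence its composition with the phantom $J\to\OO_X$ is zero.
\end{proof}

\begin{lemma}
\label{lemma_descY}
The morphism $I^{\otimes n}\to\OO_Y$ is zero for some $n$.
\end{lemma}

\begin{proof}
Let $M$ be a quasi-coherent sheaf on $X$. By Lemma~\ref{lemma_descX}, it is a direct summand of the cone of $I_0^{\otimes e}\otimes M\to M$. This cone is an iterated extension of the complexes $p_{0*}N_i$, $0\le i<e$, where $N_i=p_0^*(I_0^{\otimes i}\otimes M)$ lies in degrees $\le ec$.

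The complex $p_0^*I_0^{\otimes n}$ has countably generated cohomology and Tor-amplitude in $[n,nc]$. A countably presented flat module has projective dimension at most one. So this complex is represented by a bounded complex of projective modules in degrees $\ge n-1$. It follows that
$$\RHom(I_0^{\otimes n},p_{0*}N_i)=\RHom(p_0^*I_0^{\otimes n},N_i)$$
lies in degrees $\le ec-n+1$. Take $n=ec+3$. Then $\RHom(I_0^{\otimes n},M)$ lies in degrees $\le -2$ for every quasi-coherent sheaf $M$.

By adjunction,
$$\RHom_Y(I^{\otimes n},\pi_i\OO_Y)=\RHom_X(I_0^{\otimes n},\varphi_*\pi_i\OO_Y).$$
Hence $\RHom(I^{\otimes n},\tau^{\ge -i}\OO_Y)$ lies in degrees $\le -2$ for all $i$. By left completeness $\RHom(I^{\otimes n},\OO_Y)$ is the limit of these complexes, so it lies in degrees $\le -1$. Thus $\Hom(I^{\otimes n},\OO_Y)=0$.
\end{proof}

\begin{proposition}
\label{prop_dual}
If $Y$ has a model, then $\QCoh(Y)$ is dualizable.
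\end{proposition}

\begin{proof}
We verify the condition of Theorem~\ref{th_Ef}(1). Let $u\colon\cD\to\cD'$ be a fully faithful continuous functor. The continuous adjoint functors $p^*$ and $p_*$ induce an adjoint pair between $\QCoh(Y)\otimes\cD$ and $\QCoh(V)\otimes\cD$, and likewise for $\cD'$. Both commute with the functors induced by $u$.

Since $V$ is affine, $u$ induces a fully faithful functor on $\QCoh(V)\otimes\cD$. By adjunction, the map
$$\RHom(F,F')\to\RHom(uF,uF')$$
is an isomorphism for every $F\in\QCoh(Y)\otimes\cD$ and every $F'$ in the image of $p_*$. By Lemma~\ref{lemma_descY}, an arbitrary $F'$ is a direct summand of an iterated extension of the objects $p_*p^*(I^{\otimes i}\otimes F')$, $0\le i<n$. So the map is an isomorphism for all $F'$.
\end{proof}

\begin{theorem}
\label{th_main}
Let $Y$ be a derived algebraic stack over a field $k$ of characteristic zero. Suppose that $Y^{\cl}$ admits an affine morphism to a quasi-separated algebraic stack of finite type over $k$ with affine stabilizers. Then $\QCoh(Y)$ is compactly generated, and its compact objects are the perfect complexes.

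More generally, let $Z\subset|Y|$ be a closed subset with quasi-compact complement. Then $\QCoh_Z(Y)$ is compactly generated by the perfect complexes supported on $Z$.
\end{theorem}

\begin{proof}
Let $\varphi\colon Y^{\cl}\to X$ be a model. The algebra $\varphi_*\OO_{Y^{\cl}}$ is the union of its subalgebras of finite type. Their relative spectra are again models, and the quasi-compact open subset $Y\setminus Z$ comes from one of them. So we may assume that $Z$ is the preimage of a closed subset of $X$. Now apply Propositions~\ref{prop_dual} and~\ref{prop_glue}.
\end{proof}

\section{Integral transforms and localization}
\label{section_appl}

We give two applications of Theorem~\ref{th_main}.

The first one concerns kernels of functors. A stack is called \emph{perfect} in \cite{BFN} if it has affine diagonal and $\QCoh(Y)$ is the ind-completion of $\Perf(Y)$.

\begin{theorem}
\label{th_kernels}
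Every quasi-compact derived algebraic stack over $k$ with affine diagonal is perfect. If $Y_1\to Y\leftarrow Y_2$ are morphisms of such stacks, then
\begin{align*}
\QCoh(Y_1\times_YY_2)&\cong\QCoh(Y_1)\otimes_{\QCoh(Y)}\QCoh(Y_2)\\
&\cong\Fun_{\QCoh(Y)}(\QCoh(Y_1),\QCoh(Y_2)),
\end{align*}
where the last term is the category of continuous $\QCoh(Y)$-linear functors.
\end{theorem}

\begin{proof}
Such a stack has a model by Example~\ref{ex_models}, so it is perfect by Theorem~\ref{th_main}. For morphisms of perfect stacks the two equivalences are \cite[Theorem 1.2]{BFN}.
\end{proof}

The second application extends the localization theorem of \cite{TT}.

\begin{theorem}
\label{th_loc}
Let $Y$ be as in Theorem~\ref{th_main}, and let $Y^\circ\subset Y$ be a quasi-compact open substack with complement $Z$. A perfect complex on $Y^\circ$ extends to a perfect complex on $Y$ if and only if its class lies in the image of $K_0(Y)\to K_0(Y^\circ)$. There is a fibre sequence of nonconnective $K$-theory spectra
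$$\mathbb K(\Perf_Z(Y))\to\mathbb K(\Perf(Y))\to\mathbb K(\Perf(Y^\circ)).$$
\end{theorem}

\begin{proof}
The category $\QCoh(Y^\circ)$ is the quotient of $\QCoh(Y)$ by $\QCoh_Z(Y)$. As in the proof of Theorem~\ref{th_main}, the stack $Y^\circ$ has a model, so its compact objects are the perfect complexes. By Theorem~\ref{th_main}, both $\QCoh(Y)$ and $\QCoh_Z(Y)$ are generated by compact objects of $\QCoh(Y)$. In this situation the theorem of Thomason and Neeman \cite{Ne} identifies $\Perf(Y^\circ)$ with the idempotent completion of $\Perf(Y)/\Perf_Z(Y)$. Both assertions follow from this as in \cite{TT}.
\end{proof}

\begin{thebibliography}{BvdB}

\bibitem[AHR]{AHR} J. Alper, J. Hall, D. Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. 191 (2020).

\bibitem[BFN]{BFN} D. Ben-Zvi, J. Francis, D. Nadler, \emph{Integral transforms and Drinfeld centers in derived algebraic geometry}, J. Amer. Math. Soc. 23 (2010).

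\bibitem[BvdB]{BvdB} A. Bondal, M. Van den Bergh, \emph{Generators and representability of functors in commutative and noncommutative geometry}, Mosc. Math. J. 3 (2003).

\bibitem[Ch]{Ch} J. D. Christensen, \emph{Ideals in triangulated categories: phantoms, ghosts and skeleta}, Adv. Math. 136 (1998).

\bibitem[DG]{DG} V. Drinfeld, D. Gaitsgory, \emph{On some finiteness questions for algebraic stacks}, Geom. Funct. Anal. 23 (2013).

\bibitem[Ef]{Ef} A. I. Efimov, \emph{K-theory and localizing invariants of large categories}, arXiv:2405.12169.

\bibitem[GR]{GR} D. Gaitsgory, N. Rozenblyum, \emph{A study in derived algebraic geometry}, Vol. II, Amer. Math. Soc., 2017.

\bibitem[HNR]{HNR} J. Hall, A. Neeman, D. Rydh, \emph{One positive and two negative results for derived categories of algebraic stacks}, J. Inst. Math. Jussieu 18 (2019).

\bibitem[HR]{HR} J. Hall, D. Rydh, \emph{Perfect complexes on algebraic stacks}, Compos. Math. 153 (2017).

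\bibitem[KR]{KR} A. Khan, D. Rydh, \emph{Virtual Cartier divisors and blow-ups}, arXiv:1802.05702.

\bibitem[HA]{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem[SAG]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem[Ma]{Ma} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).

\bibitem[Ne]{Ne} A. Neeman, \emph{The connection between the K-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992).

\bibitem[Ry1]{Ry1} D. Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra 422 (2015).

\bibitem[Ry2]{Ry2} D. Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, arXiv:2311.09208.

\bibitem[Sch]{Sch} M. Schlessinger, \emph{Functors of Artin rings}, Trans. Amer. Math. Soc. 130 (1968).

\bibitem[TT]{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic K-theory of schemes and of derived categories}, The Grothendieck Festschrift, Vol. III, Birkh\"auser, 1990.

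\bibitem[To1]{To1} B. To\"en, \emph{Champs affines}, Selecta Math. 12 (2006).

\bibitem[To2]{To2} B. To\"en, \emph{Derived Azumaya algebras and generators for twisted derived categories}, Invent. Math. 189 (2012).

\end{thebibliography}

\end{document}
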